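\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\HS}{{\rm HS}}
\newenvironment{pf}{\noindent{\bf Proof. }}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\bf
Global well-posedness and non-uniqueness\\ for critical SQG on bounded domains
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip5mm

\begin{center}
\begin{minipage}{135mm}
\footnotesize
{\sc Abstract.}
We treat the critical surface quasi-geostrophic equation, without external force, on a smooth bounded planar domain with the Dirichlet condition. Every datum in $\dot B^0_{\infty,q}$, $q<\infty$, generates a unique global solution. For $q=\infty$ the same holds if the high frequency part of the datum is small, and it is false in general: on every such domain we find a bounded datum with a continuum of solutions, all regular for positive time and satisfying the energy equality. They come from an unstable discretely self-similar vortex, whose instability is detected by a trace inequality.
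\end{minipage}
\end{center}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary. The subject of this paper is the Cauchy problem
\begin{gather}
\partial_t\theta+(u\cdot\nabla)\theta+\Lambda_D\theta=0,\quad u=\nabla^\perp\Lambda_D^{-1}\theta,\qquad t>0,\ x\in\Omega,\label{QG1}\\
\theta(0,x)=\theta_0(x),\qquad x\in\Omega,\label{QG2}
\end{gather}
where $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$ and $\Lambda_D=(-\Delta_D)^{1/2}$. Our aim is to decide for which $q$ it is globally well-posed in the scaling critical space $\dot B^0_{\infty,q}$, with no restriction on the size of the data.

We begin with the case without boundary. Global regularity is due to Caffarelli and Vasseur \cite{CV} and to Kiselev, Nazarov and Volberg \cite{KNV}. Critical data were treated by Dong and Du \cite{DD} in $H^1$, by Abidi and Hmidi \cite{AH} in $\dot B^0_{\infty,1}$, and by Wang and Zhang \cite{WZ} in the closure of the smooth functions in $B^0_{\infty,\infty}$. Albritton and Bradshaw \cite{AB} constructed large self-similar solutions and proposed them as a source of non-uniqueness. Non-uniqueness is known for very weak solutions (Buckmaster, Shkoller and Vicol \cite{BSV}), and in the presence of an external force (Castro, Faraco, Mengual and Solera \cite{CFMS}, Mengual and Solera \cite{MS}). Yuzbasioglu \cite{Yu} showed that Leray solutions are unique for generic $L^2$ data. We are not aware of an earlier example of non-uniqueness of Leray solutions for the unforced critical equation.

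On bounded domains the study was started by Constantin and Ignatova \cite{CI1,CI2}, and Stokols and Vasseur \cite{SV} obtained H\"older continuity up to the boundary. Iwabuchi \cite{Iw} considered a ball and data in $\dot B^0_{\infty,q}$, with vanishing high frequency part if $q=\infty$. He obtained local solutions, which are global for small data. Constantin, Ignatova and Nguyen \cite{CIN} then proved global regularity on all smooth bounded domains, for H\"older continuous data vanishing on the boundary. Abdo and Lin \cite{AL} state global well-posedness for data in $H^1_0$.

Let us fix the function spaces. Take $\phi\in C_0^\infty(\R)$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\phi(2^{-j}\mu)=1$ for $\mu>0$, and put $\phi_j=\phi(2^{-j}\Lambda_D)$. As in \cite{IMT2,Iw},
\[
\|f\|_{\dot B^s_{\infty,q}}=\big\|\{2^{sj}\|\phi_jf\|_{L^\infty}\}_j\big\|_{\ell^q},\qquad
\|f\|_{\widetilde L^p(0,T;\dot B^s_{\infty,q})}=\big\|\{2^{sj}\|\phi_jf\|_{L^p(0,T;L^\infty)}\}_j\big\|_{\ell^q}.
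\]
We set $H^s_D=D(\Lambda_D^s)\subset L^2(\Omega)$ and
\[
X_q(T)=\widetilde L^\infty(0,T;\dot B^0_{\infty,q})\cap\widetilde L^1(0,T;\dot B^1_{\infty,q}).
\]
A {\it weak solution} on $(0,T)$ is a function $\theta\in L^3((0,T)\times\Omega)$ such that
\[
\langle\theta(t),\varphi\rangle=\langle\theta_0,\varphi\rangle+\int_0^t\!\!\int_\Omega\theta\,(u\cdot\nabla\varphi-\Lambda_D\varphi)
\]
for every Dirichlet eigenfunction $\varphi$ and almost every $t$. By interpolation, $L^3((0,T)\times\Omega)$ contains both $X_\infty(T)$ and the Leray class $L^\infty(0,T;L^2)\cap L^2(0,T;H_D^{1/2})$.

\begin{thm}\label{thm:1}
There is $\delta_0=\delta_0(\Omega)>0$ with the following property. Let $1\le q\le\infty$ and let $\theta_0\in\dot B^0_{\infty,q}$ satisfy
\begin{equation}\label{hf}
\limsup_{j\to\infty}\|\phi_j\theta_0\|_{L^\infty}\le\delta_0,
\end{equation}
which is automatic if $q<\infty$. Then \eqref{QG1}, \eqref{QG2} has a global solution
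\[
\theta\in\bigcap_{T>0}X_q(T)\cap L^\infty_{\rm loc}((0,\infty);H^3_D),
\]
and it is the only weak solution on each interval $(0,T)$. If the limit in \eqref{hf} is zero, then $\theta\in C([0,\infty);\dot B^0_{\infty,q})$.
\end{thm}

This removes from the theorems of \cite{Iw} the restrictions to a ball and to short time or small data, and it enlarges the uniqueness class. The admissible data include $H^1_0\subset\dot B^0_{\infty,2}$ and all continuous functions vanishing on $\partial\Omega$. It is natural to ask whether \eqref{hf} is needed. Our main result says that it is.

\begin{thm}\label{thm:2}
For every $\Omega$ and $x_0\in\Omega$ there is a compactly supported $\theta_0\in L^\infty(\Omega)\subset\dot B^0_{\infty,\infty}$, smooth except at $x_0$ and with $|\nabla\theta_0|\le C|x-x_0|^{-1}$, such that \eqref{QG1}, \eqref{QG2} has a continuum of distinct global weak solutions. Each of them has the following properties.
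\begin{enumerate}
\item[\rm(i)] For all $T>0$ we have $\theta\in X_\infty(T)$ and
\[
\theta-e^{-t\Lambda_D}\theta_0\in C([0,T];\dot B^0_{\infty,1})\cap L^1(0,T;\dot B^1_{\infty,1}).
\]
\item[\rm(ii)] $\theta\in C([0,\infty);L^2)\cap L^\infty_{\rm loc}((0,\infty);H^3_D)$, and for all $t>0$
\[
\|\theta(t)\|_{L^\infty}\le\|\theta_0\|_{L^\infty},\qquad
\|\theta(t)\|_{L^2}^2+2\int_0^t\|\Lambda_D^{1/2}\theta\|_{L^2}^2=\|\theta_0\|_{L^2}^2.
\]
\end{enumerate}
\end{thm}

Thus every datum in $\dot B^0_{\infty,q}$ has a unique global solution if and only if $q<\infty$. Since the datum of Theorem~\ref{thm:2} lies in $H^s$ for all $s<1$, the space $H_0^1$ is also the threshold for uniqueness in the Sobolev scale. The construction works on $\R^2$ as well; see the remark at the end of Section~\ref{sec:5}. We do not determine the best $\delta_0$.

We comment on the proofs. For Theorem~\ref{thm:1} we take global existence for smooth data from \cite{CIN}, and we prove a short time estimate for rough data. In place of the resolvent localization of \cite{Iw} we use the Poisson semigroup, which turns the dissipation into a transport in the extension variable. Estimating commutators through harmonic extensions is a known device \cite{LS}. Comparing weak solutions in $H^{-1/2}$ goes back at least to Marchand \cite{Ma}.

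Theorem~\ref{thm:2} follows the principle of Jia and \v Sver\'ak \cite{JS}, Vishik \cite{Vi} and Albritton, Bru\'e and Colombo \cite{ABC}, that instability in similarity variables gives non-uniqueness. Multiscale data have recently been used without force for other equations. We refer to Coiculescu and Palasek \cite{CP} and Hou, Qin, Song and Zhang \cite{HQSZ} for the Navier--Stokes equations, and to Coiculescu \cite{Co}, who uses nested unstable rings, for the Euler equations. The closest in mechanism is the work of Buckmaster, Coiculescu and Li \cite{BCL}, based on a growing Floquet mode of a discretely self-similar Navier--Stokes flow in $\R^3$.

Our flow is the Poisson extension of
\[
\theta_*(x)=A\cos(\kappa\log|x|).
\]
Being radial, it solves the unforced equation. For large $\kappa$ it looks locally like a Kolmogorov shear flow, whose instability is classical \cite{MeSi,FS}. The difficulty is that the unstable region moves outwards, so that a perturbation must be passed from ring to ring infinitely often. We do not follow this transfer. We show instead that, if the monodromy operator had no large eigenvalue, the traces of its powers would be too small to agree with their limits as $\kappa\to\infty$.

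Section~\ref{sec:2} contains the commutator estimates and the trace inequality. Theorem~\ref{thm:1} is proved in Section~\ref{sec:3}, the linear instability in Section~\ref{sec:4}, and Theorem~\ref{thm:2} in Section~\ref{sec:5}.

\bigskip

\noindent{\bf Notations.}
We write $\Lambda=\Lambda_D$, $P_z=e^{-z\Lambda}$ and $\cR=\nabla^\perp\Lambda^{-1}$. The norm of $L^p$ is $\|\cdot\|_p$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. The symbol $\nabla$ refers to $x$, and $D$ to all the variables. Functions on a domain are extended by zero when we regard them as elements of $L^2(\R^2)$.

\section{Preliminary}\label{sec:2}

\subsection{Besov spaces and the Poisson semigroup}

The Gaussian bounds for the Dirichlet heat kernel and its derivatives \cite{LSU}, together with subordination, give
\begin{equation}\label{P1}
\|\nabla^l\Lambda^iP_zf\|_p\le Cz^{-l-i}\|f\|_p,\qquad
\|\Lambda^iP_z\dv F\|_\infty\le Cz^{-i-1}\|F\|_\infty
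\end{equation}
for integers $i,l\ge0$, $z>0$ and $1\le p\le\infty$. The second inequality is dual to the first. The operators $\varphi(2^{-j}\Lambda)$, with $\varphi$ supported in $[1/4,4]$, are bounded on $L^\infty$ uniformly in $j$, in terms of finitely many derivatives of $\varphi$ \cite{IMT1}. Hence
\begin{equation}\label{P2}
\|\phi_jf\|_\infty\le C4^{-j}\|\Lambda^2P_{2^{-j}}f\|_\infty,\qquad
\|\Lambda^2P_z\phi_jf\|_\infty\le \frac{C4^j}{(1+2^jz)^{4}}\|\phi_jf\|_\infty.
\end{equation}
Also $\|\phi_jf\|_\infty\le C2^j\|\phi_jf\|_2$, and $\phi_j=0$ for all sufficiently negative $j$.

For $1<p<\infty$ and an integer $l\ge0$, the domain of $\Lambda^l$ in $L^p$ is a closed subspace of $W^{l,p}$ containing $C_0^\infty(\Omega)$, and it is $W_0^{1,p}$ for $l=1$ \cite{Se}. On this domain
\begin{equation}\label{P3}
\|\cR f\|_{W^{l,p}}\le C\|\Lambda^lf\|_p\le C\|f\|_{W^{l,p}}.
\end{equation}
By interpolation, $\|f\|_{H^s}+\|\cR f\|_{H^s}\le C\|\Lambda^sf\|_2$ for $s\ge0$. We shall often use that $\nabla^\perp f\cdot\nabla g=0$ on $\partial\Omega$ if $f$ and $g$ vanish there.

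\subsection{Regular solutions}

We call a solution {\it regular} on an interval $I$ if it belongs to $L^\infty(I;H_D^3)$. The following is \cite[Theorem 1]{CIN} with $m=3$.

\begin{prop}[\cite{CIN}]\label{prop:CIN}
For $\theta_0\in H^3_D$ and $T>0$ there is a unique solution in $L^\infty(0,T;H^1_0\cap H^3)$.
\end{prop}

This solution is regular. Indeed $u\cdot\nabla\theta\in L^\infty(0,T;H^2_D)$, so Duhamel's formula gives $\theta\in L^2(0,T;H_D^3)$, and $H^3_D$ is closed in $H^3$. A regular solution has $\partial_t\theta\in L^\infty(I;H^2_D)$. Thus it is continuous in $H_D^{5/2}$ and lies in $H^3_D$ at every time. Its $L^\infty$ norm does not increase \cite{CI1,CI2}. Since $\|\cR f\|_2=\|f\|_2$, two regular solutions satisfy
\begin{equation}\label{stab}
\|\theta(t)-\theta'(t)\|_2\le\exp\Big(\int_s^t\|\nabla\theta\|_\infty\Big)\|\theta(s)-\theta'(s)\|_2.
\end{equation}

\subsection{Commutator estimates}

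\begin{lem}\label{lem:comm}
Let $v$ be a Lipschitz divergence free vector field tangent to $\partial\Omega$. Then for $f\in H_0^1$
\[
\Big|\int_\Omega\Lambda f\;v\cdot\nabla f\Big|\le\|\nabla v\|_\infty\|\Lambda^{1/2}f\|_2^2.
\]
\end{lem}

\begin{pf}
We may assume that $f$ is a finite sum of eigenfunctions. The function $F=P_zf$ is harmonic in $\Omega\times(0,\infty)$, and $v\cdot\nabla F$ vanishes on the lateral boundary. By Green's formula the integral equals
\[
\iint DF\cdot D(v\cdot\nabla F)=\iint\sum_{i,l}\partial_iv_l\,\partial_iF\,\partial_lF,
\]
because $\int v\cdot\nabla|DF|^2dx=0$. Finally $\iint|DF|^2=\|\Lambda^{1/2}f\|_2^2$.
\end{pf}

Let $c:(0,\infty)\to(0,\infty)$ be a function with
\begin{equation}\label{slow}
c(s)\le\max(s/s',s'/s)^{1/4}\,c(s')\qquad(s,s'>0),
\end{equation}
and put $w_t(z)=c(t+z)(t+z)^{-3/2}z^{-1/2}$.

\begin{prop}\label{prop:comm}
Let $f\in H_D^3$ and $t>0$. Suppose that $\|\Lambda^2P_zf\|_\infty\le Xw_t(z)$ for all $z>0$. Put $\Theta=P_zf$, $U=\cR\Theta$ and $s=t+z$. Then, with $C=C(\Omega)$,
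\begin{gather}
\|\Theta\|_\infty+\|U\|_\infty\le CX\int_0^\infty\zeta w_t(\zeta)\,d\zeta,\qquad
\|D\Theta\|_\infty+\|DU\|_\infty\le CX\frac{c(s)}s,\label{C1}\\
\|\Lambda^2P_z(\cR f\cdot\nabla f)-U\cdot\nabla\Lambda^2\Theta\|_\infty\le CX^2c(s)^2s^{-5/2}(z^{-1/2}+t^{-1/2}).\label{C2}
\end{gather}
\end{prop}

\begin{pf}
We have
\[
\Theta=\int_z^\infty(\zeta-z)\Lambda^2P_\zeta f\,d\zeta,\qquad U=\frac12\int_z^\infty(\zeta-z)^2\nabla^\perp\Lambda^2P_\zeta f\,d\zeta,
\]
and $\partial_z$ acts on $f$ as $-\Lambda$. Writing $P_\zeta=P_{\zeta/2}P_{\zeta/2}$ and using \eqref{P1}, we get
\[
\|D^l\Theta\|_\infty+\|D^lU\|_\infty\le CX\int_z^\infty\zeta^{1-l}w_t(\zeta)\,d\zeta.
\]
This gives \eqref{C1}. For $l=2,3$ it gives the bound $CXz^{2-l}w_t(z)$, since $\zeta^{1/2}w_t(\zeta)$ is decreasing.

Set $F(z)=U\cdot\nabla\Theta$ and $H(z)=X^2c(s)^2s^{-5/2}z^{-1/2}$. Since $F(z)$ vanishes on $\partial\Omega$, we have $\Lambda^2F=-\Delta F$, and the Leibniz rule yields
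\[
\|\Lambda^2F-U\cdot\nabla\Lambda^2\Theta\|_\infty\le CH(z).
\]
It remains to estimate $\Lambda^2Q$, where $Q(z)=F(z)-P_zF(0)$. Both $U$ and $\Theta$ are harmonic in $(x,z)$. With $\partial_3=\partial_z$ this gives
\[
(\partial_z^2-\Lambda^2)Q=h:=2\sum_{i=1}^3\partial_iU\cdot\nabla\partial_i\Theta=\dv\mathbf h,\qquad\mathbf h:=2\sum_{i=1}^3\partial_i\Theta\,\partial_iU,
\]
and
\[
\|h\|_\infty+z\|\partial_zh\|_\infty\le CH(z),\qquad\|\mathbf h\|_\infty\le CX^2c(s)^2s^{-2}.
\]
As $Q(0)=0$ and $Q$ decays at infinity, expansion in eigenfunctions shows that
\[
Q(z)=-\frac12\int_0^\infty\Lambda^{-1}(P_{|z-\zeta|}-P_{z+\zeta})h(\zeta)\,d\zeta.
\]
We apply $\Lambda^2$ and divide the integral into three parts.

On $|\zeta-z|<z/2$ we write
\[
\int\Lambda P_{|z-\zeta|}h(\zeta)\,d\zeta=\int\Lambda P_{|z-\zeta|}\big(h(\zeta)-h(z)\big)d\zeta+2(1-P_{z/2})h(z).
\]
By \eqref{P1} this is $O(H(z))$, and so is the term with $P_{z+\zeta}$.

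On $\zeta>3z/2$ the operator $\Lambda(P_{|z-\zeta|}-P_{z+\zeta})$ has norm at most $Cz\zeta^{-2}$ on $L^\infty$. As $H$ is decreasing, this part is also $O(H(z))$.

On $\zeta<z/2$ the norm is at most $C\zeta z^{-2}$. If $z\le t$, then $H(\zeta)\le C(z/\zeta)^{1/2}H(z)$, and we again get $O(H(z))$. If $z>t$, we use $h=\dv\mathbf h$ and the second inequality in \eqref{P1}. By \eqref{slow} this part is bounded by
\[
CX^2z^{-3}\int_0^{z/2}\frac{\zeta\,c(t+\zeta)^2}{(t+\zeta)^2}d\zeta
\le CX^2c(s)^2s^{-5/2}\int_0^\infty\frac{d\zeta}{(t+\zeta)^{3/2}}.
\]
This proves \eqref{C2}.
\end{pf}

\subsection{A trace inequality}

Let $X_0$ be a contraction and $K$ a Hilbert--Schmidt operator on a complex Hilbert space. For $n\ge2$ expand $(X_0+K)^n$ into $2^n$ products. We denote by $\mathcal T_n(X_0,K)$ the sum of the traces of those products in which $K$ occurs at least twice.

\begin{lem}\label{lem:trace}
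Suppose that the spectrum of $X_0+K$ in $\{|z|>2\}$ is either empty, in which case we put $\mu=0$, or consists of one algebraically simple eigenvalue $\mu$. Then
\[
|\mathcal T_n(X_0,K)-\mu^n|\le2n\,2^n\|K\|_\HS^2.
\]
\end{lem}

\begin{pf}
Consider the regularized determinant
\[
d(z)=\det{}_2\big(1-zK(1-zX_0)^{-1}\big),\qquad |z|<1.
\]
It is holomorphic, and its zeros are the reciprocals of the eigenvalues of $X_0+K$, with their algebraic multiplicities. Moreover $|\det_2(1+Y)|\le\exp(\frac12\|Y\|_\HS^2)$. For these facts see \cite{GK,DHK}. Thus $\log|d|\le\frac12\|K\|_\HS^2$ for $|z|\le1/2$. Near zero,
\[
\log d(z)=-\sum_{l\ge2}\frac1l\tr\big(zK(1-zX_0)^{-1}\big)^l=-\sum_{n\ge2}\frac{z^n}n\mathcal T_n.
\]
The last equality holds because the products with exactly $l$ factors $K$ have total trace $n/l$ times that of those among them which begin with $K$.

If $\mu=0$, then $\log d$ is holomorphic in $|z|<1/2$. Carath\'eodory's inequality for its coefficients gives $|\mathcal T_n|\le n2^n\|K\|_\HS^2$. Otherwise put $z_*=1/\mu$ and divide $d$ by $2(z_*-z)/(1-4\bar z_*z)$. The quotient has no zero in $|z|<1/2$, has the same modulus as $d$ on $|z|=1/2$, and has modulus at least one at the origin. Hence
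\[
|\mathcal T_n-\mu^n+(4\bar z_*)^n|\le n2^n\|K\|_\HS^2.
\]
We conclude by noting that $|4z_*|<2$ and $\|K\|_\HS\ge|\mu|-1>1$.
\end{pf}

\section{Proof of Theorem \ref{thm:1}}\label{sec:3}

\begin{prop}\label{prop:uniq}
Let $\theta$ be a weak solution on $(0,T)$ with
\begin{equation}\label{U}
\|u(t)\|_\infty\le C\log(2+1/t),\qquad\|\nabla u(t)\|_\infty\le\frac1{20t}+C.
\end{equation}
Then there is no other weak solution on $(0,T)$ with the same datum.
\end{prop}

\begin{pf}
Let $\theta'$ be another one. Put $w=\theta'-\theta$, $\psi=\Lambda^{-1}w$ and $E=\|\Lambda^{-1/2}w\|_2^2$. We differentiate the squares of the eigenfunction coefficients of $\Lambda^{-1/2}P_\delta w$, sum them, and let $\delta\to0$. The limit is justified because $\cR$ is bounded on $L^3$. We find that $E$ is absolutely continuous, $E(0)=0$, and
\[
\tfrac12E'+\|w\|_2^2=\int(\theta'\,\nabla^\perp\psi+wu)\cdot\nabla\psi=\int\Lambda\psi\;u\cdot\nabla\psi.
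\]
The right hand side is at most $\|u\|_\infty\|w\|_2^2$, and $\|w\|_2^2\in L^{3/2}(0,T)$. Therefore $E(t)\le Ct^{1/4}$. On the other hand, Lemma~\ref{lem:comm} gives $E'\le(\frac1{10t}+C)E$. So $t^{-1/10}e^{-Ct}E$ is non-increasing and tends to zero as $t\to0$, and $E=0$.
\end{pf}

\noindent{\bf Proof of Theorem \ref{thm:1}.}
We may assume $\theta_0\ne0$. Put $c_j=\|\phi_j\theta_0\|_\infty$ and introduce the frequency envelope
\[
c(s)=\sum_jc_j\min\big(2^js,(2^js)^{-1}\big)^{1/4}.
\]
It satisfies \eqref{slow}, it is bounded, and it is $O(s^{-1/4})$ as $s\to\infty$. Furthermore
\[
\|\{c(2^{-j})\}_j\|_{\ell^q}\le C\|\theta_0\|_{\dot B^0_{\infty,q}},\qquad\limsup_{s\to0}c(s)\le C\limsup_{j\to\infty}c_j.
\]
By \eqref{P2}, $\|\Lambda^2P_z\theta_0\|_\infty\le C_0c(z)z^{-2}$ with $C_0=C_0(\Omega)$.

Step 1 (A priori estimate).
For $\delta>0$ let $\theta$ be the regular solution with datum $P_\delta\theta_0$, and define
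\[
X(t)=\sup_{0\le t'\le t,\ z>0}\frac{\|\Lambda^2P_z\theta(t')\|_\infty}{w_{t'}(z)}.
\]
Then $X(0)\le C_0$. The function $X$ is finite and continuous, because $\theta$ is continuous in $H_D^{5/2}$ and $z^{1/2}\|\Lambda^2P_zf\|_\infty\le Ce^{-z/C}\|\Lambda^{5/2}f\|_2$.

Fix $s>0$, and for $0\le t<s$ put $G(t)=\Lambda^2P_{s-t}\theta(t)$ and $U(t)=\cR P_{s-t}\theta(t)$. The dissipation cancels in the equation for $G$:
\[
\partial_tG+U\cdot\nabla G=U\cdot\nabla G-\Lambda^2P_{s-t}(u\cdot\nabla\theta).
\]
The field $U$ is smooth and tangent to the boundary. We integrate along its flow and use \eqref{C2}, which gives
\[
\|G(t)\|_\infty\le C_0c(s)s^{-2}+CX(t)^2c(s)^2s^{-5/2}\sqrt t.
\]
By \eqref{slow}, $c(s)\sqrt{t/s}\le c(t)$. Hence, with $C_1=C_1(\Omega)$,
\begin{equation}\label{A1}
\|\Lambda^2P_z\theta(t)\|_\infty\le\big(C_0+C_1X(t)^2c(t)\big)\frac{c(t+z)}{(t+z)^2}.
\end{equation}
In particular $X(t)\le C_0+C_1X(t)^2\sup_{(0,t]}c$.

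If $\delta_0$ is small, there is $\tau\in(0,1)$, independent of $\delta$, such that $8C_0C_1c\le1$ on $(0,\tau]$. By continuity $X(\tau)\le2C_0$. We decrease $\delta_0$ and $\tau$ once more, and obtain from \eqref{A1}, \eqref{P2} and \eqref{C1} that for $0<t\le\tau$
\begin{gather}
\|\phi_j\theta(t)\|_\infty\le Cc(2^{-j})(1+2^jt)^{-7/4},\qquad\|\Lambda^2\theta(t)\|_\infty\le Ct^{-2},\label{A2}\\
\|\theta(t)\|_\infty+\|u(t)\|_\infty\le C\log(2+1/t),\quad\|\nabla\theta(t)\|_\infty+\|\nabla u(t)\|_\infty\le\frac1{20t}.\label{A3}
\end{gather}

Step 2 (Regularity for positive time).
The function $g=\Lambda^2\theta$ satisfies
\[
\partial_tg+\Lambda g+u\cdot\nabla g=\Delta u\cdot\nabla\theta+2\sum_i\partial_iu\cdot\nabla\partial_i\theta.
\]
Let $0<t_1<\tau$. By \eqref{A2} and \eqref{A3}, both $g$ and the right hand side are bounded in $L^2$ on $[t_1,\tau]$, uniformly in $\delta$. We multiply by $\Lambda g$, and use Lemma~\ref{lem:comm} and $\|\Lambda^{1/2}g\|_2^2\le\|g\|_2\|\Lambda g\|_2$. The result is
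\[
\frac d{dt}\|\Lambda^{1/2}g\|_2^2+\|\Lambda g\|_2^2\le C.
\]
Integration against $(t-t_1)^2$ bounds $\int_{t_1}^\tau(t-t_1)^2\|\Lambda^3\theta\|_2^2\,dt$ uniformly in $\delta$.

Step 3 (Passage to the limit).
Along a sequence $\delta\to0$ the solutions converge in $C([t_1,\tau];H_0^1)$ for every $t_1>0$. By \eqref{A3} the limit $\theta$ is a weak solution with datum $\theta_0$. It satisfies \eqref{A2} and \eqref{A3}, and $\theta(t_1)\in H^3_D$ for almost every $t_1$. By Proposition~\ref{prop:uniq}, it agrees on $[t_1,\tau]$ with the global regular solution starting from $\theta(t_1)$. So $\theta$ extends globally and is regular on compact subintervals of $(0,\infty)$. Proposition~\ref{prop:uniq} now gives its uniqueness.

On $[\tau,T]$ we have $\|\phi_j\theta\|_\infty\le C_T4^{-j}$. Together with \eqref{A2} this shows that $\theta\in X_q(T)$. Each $\phi_j\theta$ is continuous in time, so the same bounds give the continuity in $\dot B^0_{\infty,q}$ when $c_j\to0$. \hfill$\Box$

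\section{Instability of a discretely self-similar vortex}\label{sec:4}

In this section the domain is $\R^2$, with polar coordinates $(r,\vartheta)$, and $\Lambda=\Lambda_{\R^2}$.

\subsection{The vortex and its monodromy operator}

For $A>0$ and $\kappa\ge1$ let
\[
\bar\theta(t)=e^{-t\Lambda}\theta_*,\qquad\bar u=\int_t^\infty\nabla^\perp\bar\theta\,dt'=\omega\,x^\perp,\qquad\omega=\int_t^\infty\frac{\partial_r\bar\theta}r\,dt'.
\]
We also put $\lambda=e^{2\pi/\kappa}$ and $b(r)=r^{-1}e^{-1/r}$.

\begin{lem}\label{lem:vortex}
With an absolute constant $C$,
\begin{equation}\label{V1}
|\partial_r\bar\theta|\le CA\min\Big(\frac r{\kappa t^2},\frac\kappa r\Big),\qquad|\omega|\le\frac{CA}{\kappa t}.
\end{equation}
If $\kappa\to\infty$, $r\to r_0>0$ and $\kappa t\to1$, then
\begin{equation}\label{V2}
\frac{\partial_r\bar\theta}{A\kappa}+b(r_0)\sin(\kappa\log r)\to0,\qquad\frac\omega A+b(r_0)\sin(\kappa\log r)\to0.
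\end{equation}
\end{lem}

\begin{pf}
We have $\bar\theta=A\operatorname{Re}E$ with $E=e^{-t\Lambda}|x|^{i\kappa}$, and $|D^lE|\le C_lt^{-l}$. By homogeneity $(t\partial_t+r\partial_r)E=i\kappa E$, so that
\[
i\kappa\frac{E_r}r=\frac{E_r}r+t\frac{\partial_tE_r}r+E_{rr}.
\]
For a radial function $F$, the numbers $F_r/r$ and $F_{rr}$ are the eigenvalues of the Hessian. Thus the right hand side is $O(t^{-2})$. Also $|E_r|\le\kappa e^{-t\Lambda}|x|^{-1}=\kappa(t^2+r^2)^{-1/2}$. These bounds give \eqref{V1}.

Let $\mathsf p$ be the Poisson kernel at time one, let $x=(r,0)$, and suppose that $\kappa t\to\tau>0$. Then
\[
\frac{E_r}{i\kappa r^{i\kappa}}=\int\mathsf p(z)\Big(\frac{|x-tz|}r\Big)^{i\kappa}\frac{(x-tz)_1}{|x-tz|^2}dz\to\frac1{r_0}\int\mathsf p(z)e^{-i\tau z_1/r_0}dz=\frac{e^{-\tau/r_0}}{r_0}.
\]
Here the region $|x-tz|<r/2$ contributes $O(t)$, and dominated convergence applies elsewhere. The case $\tau=1$ is the first limit in \eqref{V2}. The second follows by integration over $\tau\ge1$, the integrand being $O(\tau^{-2})$ by \eqref{V1}.
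\end{pf}

The functions $\bar\theta$ and $\bar u$ are smooth on $\{t\ge0\}\setminus\{(0,0)\}$ and invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. Hence, for fixed $A$ and $\kappa$,
\begin{equation}\label{V3}
|D^l\bar\theta|+|D^l\bar u|\le C_l(t+|x|)^{-l}\qquad(l\ge0).
\end{equation}
Since $\bar u\cdot\nabla\bar\theta=0$, the pair $(\bar\theta,\bar u)$ solves the nonlinear equation. The linearized equation is
\begin{equation}\label{lin}
\partial_tf+\Lambda f+\bar u\cdot\nabla f+\cR f\cdot\nabla\bar\theta=0.
\end{equation}
For $t>0$ the operator $\bar u\cdot\nabla$ is skew and bounded from $H^{1/2}$ to $H^{-1/2}$. By Lions' theorem, \eqref{lin} is uniquely solvable in $L^2_tH^{1/2}$ for $L^2$ data at a positive time, and the solution satisfies the energy identity. Let $\cU(t,s)$ be the solution operator on $L^2(\R^2)$, so that $\|\cU(t,s)\|\le(t/s)^C$. With the unitary dilation $Sf=\lambda f(\lambda\,\cdot)$ we define
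\[
M=S\,\cU(\lambda,1).
\]
By the scale invariance, $M^n=S^n\cU(\lambda^n,1)$.

\begin{prop}\label{prop:inst}
There are $A$ and $\kappa$ such that $\lambda^{3/2}<2$ and the spectral radius of $M$ is larger than $2$.
\end{prop}

\subsection{The Kolmogorov flow}

Fix $k=9/10$. On $L^2(\R_y)$, with $D_y=-i\partial_y$, consider
\[
J=ik\sin y,\qquad L=J\big(1-(k^2+D_y^2)^{-1/2}\big).
\]
The Bloch transform $f\mapsto(\hat f(p+j))_{j\in\mathbb Z}$, $|p|\le1/2$, decomposes $L$ into the operators $L_p=J\Gamma_p$ on $\ell^2(\mathbb Z)$. Here
\[
(Jf)_j=\tfrac k2(f_{j-1}-f_{j+1}),\qquad\Gamma_p=\operatorname{diag}(\gamma_j),\quad\gamma_j=1-\big(k^2+(p+j)^2\big)^{-1/2}.
\]
Note that $\|L_p-J\|_\HS\le C$. The next lemma is proved by a standard index count; compare \cite{LZ}.

\begin{lem}\label{lem:kol}
There is a continuous function $\sigma\ge0$ on $[-1/2,1/2]$, with $\sigma(0)>0$ and $\sigma(p)=0$ for $|p|\ge0.45$, such that the following holds. The spectrum of $L_p$ in $\{\operatorname{Re}z>0\}$ is empty if $\sigma(p)=0$, and it consists of the algebraically simple eigenvalue $\sigma(p)$ otherwise.
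\end{lem}

\begin{pf}
The operator $L_p$ is a compact perturbation of the skew-adjoint operator $J$. So its spectrum in the right half plane consists of isolated eigenvalues of finite multiplicity. The form $\langle\Gamma_pf,f\rangle$ is conserved by $e^{tL_p}$. Letting $t\to-\infty$, we see that it vanishes on the span of the corresponding generalized eigenvectors.

Since $k^2+1/4>1$, we have $\gamma_j>0$ for $j\ne0$. Therefore this span has dimension at most one. It is trivial if $\gamma_0>0$, which is the case for $|p|\ge0.45$. As the matrix $L_p$ is real, the eigenvalue is real. Its continuity follows from the norm continuity of $p\mapsto L_p$.

Let $p=0$, so that $\gamma_0<0$. Denote by $\ell^2_{\rm o}$ and $\ell^2_{\rm e}$ the sequences supported on odd and on even indices. The form $\langle\Gamma_0f,g\rangle$ is an equivalent inner product on $\ell^2_{\rm o}$. The operator $L_0^2$ preserves $\ell^2_{\rm o}$ and is self-adjoint for this inner product, because
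\[
\langle\Gamma_0L_0^2f,g\rangle=-\langle\Gamma_0J\Gamma_0f,J\Gamma_0g\rangle.
\]
Since $J$ is skew-adjoint and injective, $J\Gamma_0\ell^2_{\rm o}$ is dense in $\ell^2_{\rm e}$. As $\gamma_0<0$, the last expression is positive for some $f=g$. Hence $L_0^2$ has a positive spectral point, and $L_0$ has a non-zero real one. Conjugation by $\operatorname{diag}((-1)^j)$ changes $L_0$ into $-L_0$, and so $\sigma(0)>0$.
\end{pf}

\subsection{Proof of Proposition \ref{prop:inst}}

We fix $\alpha>0$ and take
\[
\kappa=m/k,\qquad A=\alpha\kappa/(2\pi),\qquad m\in\mathbb N,\quad m\to\infty.
\]
In this proof $C$ denotes absolute constants, and $C_n$ constants depending only on $n$.

Step 1 (Reduction to one angular mode).
The functions
\[
r^{-1}f(y)e^{im\vartheta},\qquad y=\kappa\log r,\quad f\in L^2(\R_y),
\]
form a subspace of $L^2(\R^2)$ which is invariant under $\cU$ and $S$. Its norm is a constant multiple of $\|f\|_{L^2(\R_y)}$, and $S$ acts on it by $f\mapsto f(\cdot+2\pi)$. The formula for the Fourier transform of homogeneous distributions gives
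\[
mr^{-1}\Lambda^{-1}\big(r^{-1+i\kappa p}e^{im\vartheta}\big)=G_m(p)\,r^{-1+i\kappa p}e^{im\vartheta},
\]
where
\[
G_m(p)=\frac m2\,\frac{\Gamma(\bar z)\,\Gamma(z+\frac12)}{\Gamma(\bar z+\frac12)\,\Gamma(z+1)},\qquad z=\frac{m+i\kappa p}2.
\]
Thus $|G_m(p)|=m/(2|z|)=k(k^2+p^2)^{-1/2}$. By Stirling's formula, $G_m(p)\to k(k^2+p^2)^{-1/2}$ pointwise, and hence in $L^2(\R)$.

We have $\bar u\cdot\nabla=\omega\partial_\vartheta$ and $\cR f\cdot\nabla\bar\theta=-r^{-1}\partial_r\bar\theta\,\partial_\vartheta\Lambda^{-1}f$. Substituting $t=\kappa^{-1}\lambda^s$, $0\le s\le1$, we transform \eqref{lin} into
\begin{equation}\label{mode}
\partial_sf=-2\pi\kappa^{-2}\lambda^s\Lambda f-iV_0f+B(s)f,\qquad B(s)=iV_1G_m(D_y).
\end{equation}
Here $V_0=2\pi\kappa^{-2}\lambda^sm\omega$ and $V_1=2\pi\kappa^{-2}\lambda^s\partial_r\bar\theta$ are real, and by \eqref{V1}
\begin{equation}\label{V4}
|V_0|\le C\alpha,\qquad|V_1|\le C\alpha\min(r,1/r).
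\end{equation}
In particular $\|B\|\le C\alpha$. Since $dy=\kappa\,dr/r$, also
\[
\|B\|_\HS^2=(2\pi)^{-1}\|V_1\|_{L^2(\R_y)}^2\|G_m\|_{L^2}^2\le C\alpha^2\kappa.
\]

Let $W(s)$ be the solution operator of \eqref{mode} from time $0$. Let $W_0(s,s')$ be the one with $B$ omitted, which is a contraction. Then
\[
SW(1)=X_m+K_m,\qquad X_m=SW_0(1,0),\quad K_m=\int_0^1SW_0(1,s)B(s)W(s)\,ds,
\]
and
\begin{equation}\label{KHS}
\|K_m\|_\HS^2\le Ce^{C\alpha}\kappa.
\end{equation}
The exponential growth rate of $\|\cU(\lambda^nt,t)\|$ in $n$ does not depend on $t$. So it suffices to find $\alpha$ such that $X_m+K_m$ has spectral radius larger than $2$ for all large $m$.

Step 2 (The limit of the traces).
For $\beta\ge0$ put $\mathcal T_n(\beta,p)=\mathcal T_n(e^{\beta J},e^{\beta L_p}-e^{\beta J})$. We claim that for each $n\ge2$
\begin{equation}\label{szego}
\lim_{m\to\infty}\frac{2\pi}\kappa\mathcal T_n(X_m,K_m)=\int_0^\infty\!\!\int_{-1/2}^{1/2}e^{2\pi inp}\,\mathcal T_n(\alpha b(r),p)\,dp\,\frac{dr}r.
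\end{equation}

Let $\chi$ be the characteristic function of $[0,2\pi)$. For an operator $Y$ and $r>0$ we write $Y^{[r]}=S^jYS^{-j}$, where $j=\lfloor\kappa\log r/2\pi\rfloor$. Fix $r$ and put $\beta=\alpha b(r)$. By \eqref{V2} and \eqref{V4},
\[
-iV_0^{[r]}\to\beta J,\qquad B(s)^{[r]}\to\beta(L-J)
\]
strongly and boundedly. For $f\in C_0^\infty(\R_y)$ the identity $\|\Lambda\,\cdot\|_2=\|\nabla\,\cdot\|_2$ gives $\|\Lambda^{[r]}f\|=O(\kappa)$. So the contraction semigroup generated by $-\kappa^{-2}\Lambda^{[r]}$ tends strongly to the identity, locally uniformly in time. By the Dyson series,
\begin{equation}\label{strong}
W(s)^{[r]}\to e^{s\beta L},\qquad W_0(s,s')^{[r]}\to e^{(s-s')\beta J}\qquad\text{strongly}.
\end{equation}

Consider one of the products defining $\mathcal T_n(X_m,K_m)$. After a cyclic permutation it has the form $K_mY$, where $Y$ still contains a factor $K_m$. Its trace is $\int_0^1\tr(B(s)Z(s))\,ds$, with $Z(s)=W(s)YSW_0(1,s)$. Decomposing $\R_y$ into periods, we have
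\begin{equation}\label{cell}
\frac{2\pi}\kappa\tr(BZ)=\int_0^\infty\tr\big(\chi B^{[r]}\cdot Z^{[r]}\chi\big)\frac{dr}r.
\end{equation}
We regard this as a pairing in the Hilbert space $\mathcal H=L^2(dr/r;\HS)$.

The first factor $\chi B^{[r]}$ converges in norm in $\mathcal H$. This follows from \eqref{V2}, the majorant \eqref{V4}, and the $L^2$ convergence of $G_m$. The second factor is bounded in $\mathcal H$, since
\[
\int_0^\infty\|Z^{[r]}\chi\|_\HS^2\frac{dr}r=\frac{2\pi}\kappa\|Z\|_\HS^2
\]
and \eqref{KHS} holds. It is bounded in operator norm as well, and it converges strongly for each $r$ by \eqref{strong}. Testing with rank one operators times functions in $C_0^\infty(0,\infty)$, we see that it converges weakly in $\mathcal H$. So we may pass to the limit in \eqref{cell}, and then in the integral over $s$.

The limit operators commute with $S$. For two such operators with square integrable Hilbert--Schmidt Bloch fibres, $\tr(\chi YY'\chi)=\int\tr(Y_pY'_p)\,dp$. The fibre of $S$ is the scalar $e^{2\pi ip}$, and each product contains $S$ exactly $n$ times. We undo the cyclic permutation in each fibre and sum over the products. This gives \eqref{szego}.

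Step 3 (Conclusion).
Suppose that, for every $\alpha$, the spectral radius of $X_m+K_m$ is at most $2$ for infinitely many $m$. By Lemma~\ref{lem:trace} and \eqref{KHS}, the right hand side of \eqref{szego} is then bounded by $C_ne^{C\alpha}$.

We next apply Lemma~\ref{lem:trace} in each fibre. This is possible by Lemma~\ref{lem:kol} and the bound $\|e^{\beta L_p}-e^{\beta J}\|_\HS\le C\beta e^{C\beta}$. If $e^{\beta\sigma(p)}>2$, then $\mu=e^{\beta\sigma(p)}$ and $1\le C\beta$. Otherwise $\mu=0$ and $e^{n\beta\sigma(p)}-1\le C_n\beta$. In both cases, for $\beta=\alpha b(r)\le\alpha$,
\[
\big|\mathcal T_n(\beta,p)-(e^{n\beta\sigma(p)}-1)\big|\le C_ne^{C\alpha}b(r).
\]
Note that $\int_0^\infty b\,dr/r=1$. For $\ell>0$ define
\[
\nu_\ell(p)=\int_0^\infty\big(e^{\ell b(r)\sigma(p)}-1\big)\frac{dr}r.
\]
Taking $\alpha=\ell/n$, we obtain an absolute constant $C_*$ such that
\begin{equation}\label{four}
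\Big|\int_{-1/2}^{1/2}e^{2\pi inp}\nu_\ell(p)\,dp\Big|\le C_ne^{C_*\ell/n}\qquad(n\ge2,\ \ell>0).
\end{equation}

The function $\nu_\ell$ is non-negative and supported in $|p|\le0.45$. Since $\sigma(0)>0$, there is $\sigma_*>0$ with $\int\nu_\ell\,dp\ge C^{-1}e^{\sigma_*\ell}$ for large $\ell$. Fix $n_0\ge2$ with $C_*/n_0<\sigma_*$. By Runge's theorem, $z^{-n_0}$ is a uniform limit of polynomials on the arc $\{e^{2\pi ip}:|p|\le0.45\}$. Hence there is a finite sum with
\[
\Big|1-\sum_{n\ge n_0}a_ne^{2\pi inp}\Big|\le\frac12\qquad(|p|\le0.45).
\]
We integrate against $\nu_\ell$ and use \eqref{four}. This gives $\frac12\int\nu_\ell\,dp\le C'e^{C_*\ell/n_0}$ with $C'$ independent of $\ell$, which is false for large $\ell$. Since $\lambda\to1$ as $m\to\infty$, the proposition is proved. \hfill$\Box$

\section{Proof of Theorem \ref{thm:2}}\label{sec:5}

We fix $A$ and $\kappa$ as in Proposition~\ref{prop:inst} and assume $x_0=0$. From now on $\Lambda=\Lambda_D$ again, and constants may depend on $A$, $\kappa$ and $\Omega$.

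\subsection{An approximate solution}

\begin{lem}\label{lem:app}
There are $\eta,\zeta\in C_0^\infty(\Omega)$, with $\eta=1$ near the origin, such that the following holds for $\theta_0=\eta\theta_*+\zeta$. There is a smooth function $\theta^{(2)}$ on $(0,1]\times\Omega$, supported in a fixed compact subset of $\Omega$, with $|\nabla^l\theta^{(2)}|\le C_lt^{1-l}$, such that
\[
\tilde\theta=P_t\theta_0+\theta^{(2)},\qquad\tilde u=\cR\tilde\theta,\qquad\mathcal E=\partial_t\tilde\theta+\Lambda\tilde\theta+\tilde u\cdot\nabla\tilde\theta
\]
satisfy $\mathcal E(t)\in H_D^2$ and
\begin{gather}
|\nabla(\tilde\theta-\bar\theta)|\le C,\qquad\tilde u-\bar u\to0\ \text{ as }(t,x)\to(0,0),\label{B1}\\
\|\nabla^l\tilde\theta\|_\infty+\|\nabla^l\tilde u\|_\infty\le C_lt^{-l},\qquad\|\mathcal E\|_2\le Ct^{1/2},\qquad\|\Delta\mathcal E\|_2\le Ct^{-3/2}.\label{B2}
\end{gather}
\end{lem}

\begin{pf}
Fix $\eta$, and let $\zeta$ be arbitrary for the moment. Put $\theta^{(1)}=P_t\theta_0$ and $u^{(1)}=\cR\theta^{(1)}=\int_t^\infty\nabla^\perp\theta^{(1)}dt'$. The function $h=\theta^{(1)}-\bar\theta$ is bounded and harmonic in $(t,x)$, with the smooth trace $(\eta-1)\theta_*+\zeta$ at $t=0$. Therefore $h$ and
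\[
v:=u^{(1)}-\bar u=\int_t^1\nabla^\perp h\,dt'+(u^{(1)}-\bar u)(1)
\]
are smooth on $[0,1]\times\Omega$. Since $\theta_0$ vanishes near $\partial\Omega$, odd reflection in $t$ and the Schauder estimates show that they are smooth on $[0,1]\times\overline\Omega$.

The vector $v(0,0)$ equals a fixed vector plus $\cR\zeta(0)$. By \eqref{P3}, the map $\zeta\mapsto\cR\zeta(0)$ is continuous from $W^{1,4}_0$ to $\R^2$. It is onto, as one sees from $\zeta=\Lambda(\eta x_i)$. So it is onto on the dense subspace $C_0^\infty(\Omega)$, and we choose $\zeta$ such that $v(0,0)=0$.

Since $\bar u\cdot\nabla\bar\theta=0$, we have
\[
\mathcal N:=u^{(1)}\cdot\nabla\theta^{(1)}=v\cdot\nabla\bar\theta+u^{(1)}\cdot\nabla h.
\]
By \eqref{V3} and $|v|\le C(t+|x|)$, it follows that $|D^l\mathcal N|\le C_l(t+|x|)^{-l}$. Take $\eta_1\in C_0^\infty(\Omega)$ equal to one near the support of $\theta_0$, and define $\theta^{(2)}=-t\eta_1\mathcal N$ and $u^{(2)}=\cR\theta^{(2)}$. Then $|\nabla^l\theta^{(2)}|\le C_lt(t+|x|)^{-l}$. By \eqref{P3} and the Gagliardo--Nirenberg inequality,
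\[
\|u^{(2)}\|_{W^{l,4}}\le C_lt^{1-l},\qquad\|\nabla^lu^{(2)}\|_\infty\le C_lt^{1/2-l}.
\]
This proves \eqref{B1} and the first bound in \eqref{B2}.

The error is
\[
\mathcal E=(1-\eta_1)\mathcal N-t\eta_1\partial_t\mathcal N+u^{(1)}\cdot\nabla\theta^{(2)}+\Lambda\theta^{(2)}+u^{(2)}\cdot\nabla\tilde\theta,
\]
and every term vanishes on $\partial\Omega$. We check that each term is $O(t^{1/2-l})$ in $H^l$. The first is smooth on $[0,1]\times\overline\Omega$ and vanishes at $t=0$, so it is $O(t)$. For the next three we use $\|t(t+|x|)^{-1-l}\|_2\le Ct^{1/2-l}$, together with $\|\Lambda\theta^{(2)}\|_{H^l}\le C\|\theta^{(2)}\|_{H^{l+1}}$. For the last we use H\"older's inequality and $\|\nabla^i\tilde\theta\|_4\le Ct^{1/2-i}$ for $i\ge1$.
\end{pf}

\subsection{Comparison with the linearized flow}

Let $\Omega_i=R_i\Omega$ with $R_i\to\infty$, or let $\Omega_i=\R^2$ for all $i$. We denote by $\Lambda_i$ and $\cR_i$ the operators on $\Omega_i$.

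\begin{lem}\label{lem:cpt}
Let $T>1$, and let $g_i$ solve
\[
\partial_tg_i+\Lambda_ig_i+(u_i+\delta_i\cR_ig_i)\cdot\nabla g_i+\cR_ig_i\cdot\nabla\theta_i=F_i\quad\text{on }[1,T]\times\Omega_i,
\]
with $\dv u_i=0$ and with the energy identity
\begin{equation}\label{en}
\tfrac12\tfrac d{dt}\|g_i\|_2^2+\|\Lambda_i^{1/2}g_i\|_2^2=\int g_i\,(F_i-\cR_ig_i\cdot\nabla\theta_i).
\end{equation}
Suppose that $\delta_i\to0$, $\sup_t\|F_i\|_2\to0$, $\sup_{[1,T]\times\Omega_i}|\nabla(\theta_i-\bar\theta)|\to0$, and $u_i\to\bar u$ locally uniformly. If $g_i(1)\rightharpoonup g_*$ in $L^2(\R^2)$, then
\[
\limsup_i\|g_i(T)-\cU(T,1)g_*\|_2\le\limsup_i\|g_i(1)-g_*\|_2.
\]
\end{lem}

\begin{pf}
We first record three facts.

(a) $\|\Lambda_{\R^2}^{1/2}g\|_2\le\|\Lambda_i^{1/2}g\|_2$. Indeed $e^{-z\Lambda_i}g$, extended by zero, competes in the Dirichlet principle on $\R^3_+$.

(b) $\Lambda_i\varphi\to\Lambda_{\R^2}\varphi$ in $L^2$ for $\varphi\in C_0^\infty(\R^2)$. This follows from $\Lambda_i\varphi=\Lambda_i(1+\Lambda_i^2)^{-1}(1-\Delta)\varphi$ and the strong resolvent convergence of the Dirichlet Laplacians.

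(c) If $g_i\rightharpoonup g$, then $\cR_ig_i\rightharpoonup\cR_{\R^2}g$. Indeed the fields $\nabla\Lambda_i^{-1}g_i$ are bounded in $L^2(\R^2)$ and curl free, and by (b)
\[
\langle\nabla\Lambda_i^{-1}g_i,\nabla\varphi\rangle=\langle g_i,\Lambda_i\varphi\rangle\to\langle g,\Lambda_{\R^2}\varphi\rangle.
\]

By \eqref{en} and (a), $g_i$ is bounded in $L^\infty_tL^2\cap L^2_tH^{1/2}(\R^2)$. By the equation, $\frac d{dt}\langle g_i,\varphi\rangle$ is bounded for each test function $\varphi$. Thus, along a subsequence, $g_i(t)\rightharpoonup g(t)$ for every $t$, and $g_i\to g$ in $L^2_tL^2_{\rm loc}$. By (b) and (c), $g$ solves \eqref{lin}. Hence $g(t)=\cU(t,1)g_*$, and the whole sequence converges.

Since $\nabla\bar\theta$ tends to zero at infinity, $g_i\nabla\theta_i\to g\nabla\bar\theta$ strongly in $L^2_tL^2$. So the time integral of the right hand side of \eqref{en} converges to the corresponding term for $g$. The dissipation is lower semicontinuous by (a). Comparing with the energy identity for $g$, we obtain
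\[
\limsup_i\|g_i(T)\|_2^2-\|g(T)\|_2^2\le\limsup_i\|g_i(1)\|_2^2-\|g_*\|_2^2.
\]
By weak convergence this is the assertion.
\end{pf}

\subsection{Construction of the solutions}

For a regular solution $\theta$, the difference $f=\theta-\tilde\theta$ satisfies
\begin{equation}\label{diff}
\partial_tf+\Lambda f+(\tilde u+\cR f)\cdot\nabla f+\cR f\cdot\nabla\tilde\theta=-\mathcal E.
\end{equation}

Step 1 (The unstable subspace).
Apply Lemma~\ref{lem:cpt} to solutions of \eqref{lin}, with $g_*=0$ and $T=\lambda$. It shows that $\limsup\|Mg_i\|_2\le\limsup\|g_i\|_2$ for every weakly null sequence. So the essential norm of $M$ is at most one, and the spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Choose $a\in(0,1/2)$ such that the circle $|z|=\lambda^{1+a}$ does not meet the spectrum. Let $\Pi$ be the spectral projection for its exterior. It preserves real functions. By Proposition~\ref{prop:inst}, the space $\mathcal V$ of real functions in its range has finite positive dimension. Put
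\[
T=\lambda^N,\qquad\mathcal A=T^{-1-a}M^N,
\]
where $N$ is so large that
\begin{equation}\label{hyp}
\|\mathcal A|_{\ker\Pi}\|\le\tfrac14,\qquad\|(\mathcal A|_{\mathcal V})^{-1}\|\le\tfrac14,\qquad5T^{-1}(1+\|\Pi\|)\le\tfrac14.
\end{equation}
Approximating a basis of $\mathcal V$, we also find a linear map $\mathcal J:\mathcal V\to C_0^\infty(\R^2)$ with
\begin{equation}\label{lift}
\Pi\mathcal J=\mathrm{Id},\qquad\|(1-\Pi)\mathcal J\|\le\frac1{2(2+\|\mathcal A\|)}.
\end{equation}

Step 2 (One time step).
Let $t_j=T^{-j}$ and $f_j(x)=t_j^{-a}f(t_j,t_jx)$, so that $\|f_j\|_2=t_j^{-1-a}\|f(t_j)\|_2$. We claim that, for all large $j$, every regular solution on $[t_j,t_{j-1}]$ with $\|f_j\|_2\le2$ satisfies
\begin{equation}\label{step}
\|f_{j-1}-\mathcal Af_j\|_2\le5T^{-1}.
\end{equation}

Put $g(t,x)=t_j^{-a}f(t_jt,t_jx)$. Then $g(1)=f_j$, and
\[
f_{j-1}-\mathcal Af_j=T^{-1-a}S^N\big(g(T)-\cU(T,1)g(1)\big).
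\]
By \eqref{diff}, $g$ solves the equation of Lemma~\ref{lem:cpt} on $t_j^{-1}\Omega$, with $\delta=t_j^a$, with coefficients $\tilde u(t_j\cdot)$ and $\tilde\theta(t_j\cdot)$, and with $\|F\|_2\le Ct_j^{1/2-a}$. The remaining hypotheses follow from \eqref{B1} and the scale invariance of $\bar\theta$ and $\bar u$.

Suppose that \eqref{step} fails along a sequence $j\to\infty$. We may assume that $g(1)\rightharpoonup g_*$, and then $\limsup\|g(1)-g_*\|_2\le2$. We apply Lemma~\ref{lem:cpt} to $g$, and also to $\cU(t,1)g(1)$. This gives $\limsup\|g(T)-\cU(T,1)g(1)\|_2\le4$, a contradiction.

Step 3 (A shooting argument).
Let $j_0$ be so large that \eqref{step} holds and the functions in $\mathcal J\mathcal V$ are supported in $t_j^{-1}\Omega$ for all $j\ge j_0$. Let $\mathcal B$ be the closed unit ball of $\mathcal V$, and fix $\xi\in\mathcal B$ and $n>j_0$. We construct a regular solution on $[t_n,t_{j_0}]$ with
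\begin{equation}\label{shoot}
f_n\in\mathcal J\mathcal B,\qquad\|f_j\|_2\le2\quad(j_0\le j\le n),\qquad\Pi f_{j_0}=\xi.
\end{equation}

Let $(\xi_j)_{j_0<j\le n}\in\mathcal B^{n-j_0}$ be given, and set $\xi_{j_0}=\xi$. We start from $f_n=\mathcal J\xi_n$. When $f_j$ is known, we solve \eqref{QG1} on $[t_j,t_{j-1}]$ by Proposition~\ref{prop:CIN}. We write the rescaled difference at time $t_{j-1}$ as $f'_{j-1}=\mathcal Af_j+e_j$, and then reset it to
\[
f_{j-1}=f'_{j-1}+\mathcal J(\xi_{j-1}-\Pi f'_{j-1}).
\]
The new datum is again in $H_D^3$, and $\Pi f_j=\xi_j$ for all $j$.

We show by induction that $\|(1-\Pi)f_j\|_2\le1$. This holds for $j=n$ by \eqref{lift}. If it holds for $j$, then $\|f_j\|_2\le2$. By \eqref{step} and \eqref{hyp}, both $\Pi e_j$ and $(1-\Pi)e_j$ have norm at most $1/4$. Hence
\[
\|(1-\Pi)f'_{j-1}\|_2\le\tfrac12,\qquad\|\xi_{j-1}-\Pi f'_{j-1}\|_2\le2+\|\mathcal A\|,
\]
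and \eqref{lift} gives the bound for $j-1$.

It follows that
\[
(\xi_j)_j\mapsto\big((\mathcal A|_{\mathcal V})^{-1}(\xi_{j-1}-\Pi e_j)\big)_j
\]
maps $\mathcal B^{n-j_0}$ into itself. It is continuous by \eqref{stab}, so it has a fixed point by Brouwer's theorem. At the fixed point $\Pi f'_{j-1}=\mathcal A\xi_j+\Pi e_j=\xi_{j-1}$. Thus no reset takes place, and we have a single solution satisfying \eqref{shoot}.

Step 4 (Higher order estimates).
In this step the constants do not depend on $j_0$, $n$ or $\xi$. The $L^2$ estimate for \eqref{diff} between consecutive times $t_j$, with \eqref{B2} and \eqref{shoot}, gives
\begin{equation}\label{L2}
\|f(t)\|_2\le Ct^{1+a}\qquad(t_n\le t\le t_{j_0}).
\end{equation}
Put $Y=\|\Lambda^2f\|_2$ and $Z=\|\Lambda^{5/2}f\|_2$. All terms in \eqref{diff} belong to $H^2_D$. We apply $\Delta$ and multiply by $\Delta f$; the transport of $\Delta f$ contributes nothing. By \eqref{B2}, the remaining terms containing $\tilde\theta$, $\tilde u$ or $\mathcal E$ are bounded by
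\[
C\big(t^{-1}Y+t^{-2}\|\Lambda f\|_2+t^{-3}\|f\|_2+t^{-3/2}\big)Y\le C\big(t^{-1}Y^2+t^{-5}\|f\|_2^2+t^{-2}\big).
\]
By $H^{1/2}\subset L^4$ and interpolation, the cubic terms are bounded by
\[
C\big(\|\nabla f\|_4+\|\nabla\cR f\|_4\big)Y\|\Delta f\|_4\le C\|\Lambda^{3/2}f\|_2YZ\le C\|\Lambda f\|_2Z^2.
\]
As long as $tY\le1$, we have $\|\Lambda f\|_2^2\le\|f\|_2Y\le Ct^a$. So the cubic terms are absorbed if $j_0$ is large. Moreover $t^{-1}Y^2\le\varepsilon Z^2+C_\varepsilon t^{-5}\|f\|_2^2$ for every $\varepsilon>0$. Using \eqref{L2} and $2a<1$, we arrive at
\[
\frac d{dt}(t^2Y^2)+t^2Z^2\le Ct^{2a-1}.
\]
Since $f_n\in\mathcal J\mathcal B$, we have $t_nY(t_n)\le Ct_n^a$. We now fix $j_0$ so large that the continuity argument closes, and obtain
\begin{equation}\label{H2}
t^2Y(t)^2+\int_{t_n}^ts^2Z(s)^2ds\le Ct^{2a}\qquad(t_n\le t\le t_{j_0}).
\end{equation}

Step 5 (The limit $n\to\infty$).
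By \eqref{H2} and the equation, a subsequence converges in $C([t',t_{j_0}];H^1_0)$ for every $t'>0$. The limit $\theta=\tilde\theta+f$ solves \eqref{QG1} on $(0,t_{j_0}]$. It satisfies \eqref{L2} and \eqref{H2} with $t_n$ replaced by zero, and $\Pi f_{j_0}=\xi$. Hence different $\xi\in\mathcal B$ give different solutions.

By the Bernstein inequality and interpolation,
\[
\|f(t)\|_{\dot B^0_{\infty,1}}\le C\|f\|_2^{1/2}Y^{1/2}\le Ct^a,\qquad
\int_{t/2}^t\|f\|_{\dot B^1_{\infty,1}}\le C\int_{t/2}^t\|f\|_2^{1/5}Z^{4/5}\le Ct^a.
\]
Also $\|\phi_j\theta^{(2)}\|_\infty\le C\min(t,4^{-j}t^{-1})$. So $\theta^{(2)}$ tends to zero in $\dot B^0_{\infty,1}$ as $t\to0$ and is bounded in $\dot B^1_{\infty,1}$. Therefore $\theta-P_t\theta_0$ tends to zero in $\dot B^0_{\infty,1}\subset L^\infty$ and belongs to $L^1(0,t_{j_0};\dot B^1_{\infty,1})$. In particular $\theta$ is a weak solution with datum $\theta_0$, and $\theta(t)\to\theta_0$ in $L^2$.

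For each $t'\in(0,t_{j_0})$ we have $\theta(t')\in H_D^2\subset\dot B^0_{\infty,1}$. By Theorem~\ref{thm:1}, $\theta$ extends globally and is regular on compact subintervals of $(0,\infty)$. Since $P_t\theta_0\in X_\infty(T')$ for all $T'$ by \eqref{P2}, property (i) follows. The maximum principle and the energy equality hold from any positive initial time $t'$, and letting $t'\to0$ gives (ii). The proof of Theorem~\ref{thm:2} is complete. \hfill$\Box$

\bigskip

\noindent{\bf Remark.}
If $\Omega$ is a ball centred at $x_0$, we may take $\eta$ radial and $\zeta=0$. Then $\theta^{(2)}=\mathcal E=0$, the datum is radial, and $e^{-t\Lambda_D}\theta_0$ is itself one of the solutions.

The same choice works on $\R^2$. Lemma~\ref{lem:cpt} covers this case, and \cite{DD} replaces Proposition~\ref{prop:CIN} and the final continuation. Steps 1--4 are unchanged, with homogeneous Sobolev norms. In Step 5 the convergence is local in $x$, which suffices because $\Pi$ has finite rank. Thus the unforced critical equation on $\R^2$ also has a continuum of Leray solutions with a common bounded, compactly supported datum.

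\begin{thebibliography}{99}
\footnotesize

\bibitem{AL} E. Abdo and Q. Lin, {\it Long-time dynamics of the forced critical SQG on bounded domains}, arXiv:2409.05209 (the version with this title).

\bibitem{AH} H. Abidi and T. Hmidi, {\it On the global well-posedness of the critical quasi-geostrophic equation}, SIAM J. Math. Anal. 40 (2008).

\bibitem{AB} D. Albritton and Z. Bradshaw, {\it Non-decaying solutions to the critical surface quasi-geostrophic equations with symmetries}, arXiv:2011.10856.

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, {\it Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

\bibitem{BCL} Buckmaster, Coiculescu and Li, work on non-uniqueness for the unforced Navier--Stokes equations, as described in {\it The stability and uniqueness of the power-law vortex}, arXiv:2612.10078.

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, {\it Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).

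\bibitem{CV} L. Caffarelli and A. Vasseur, {\it Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation}, Ann. of Math. 171 (2010), 1903--1930.

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, {\it Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.

\bibitem{Co} M. P. Coiculescu, {\it Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part I}, arXiv:2610.30655.

\bibitem{CP} M. P. Coiculescu and S. Palasek, {\it Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint (2025).

\bibitem{CI1} P. Constantin and M. Ignatova, {\it Critical SQG in bounded domains}, Ann. PDE 2 (2016), no. 8.

\bibitem{CI2} P. Constantin and M. Ignatova, {\it Remarks on the fractional Laplacian with Dirichlet boundary conditions and applications}, Int. Math. Res. Not. (2017), 1653--1673.

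\bibitem{CIN} P. Constantin, M. Ignatova and Q.-H. Nguyen, {\it Global regularity for critical SQG in bounded domains}, Comm. Pure Appl. Math. 78 (2025), 3--59; arXiv:2312.12265.

\bibitem{DHK} M. Demuth, M. Hansmann and G. Katriel, {\it On the discrete spectrum of non-selfadjoint operators}, J. Funct. Anal. 257 (2009).

\bibitem{DD} H. Dong and D. Du, {\it Global well-posedness and a decay estimate for the critical dissipative quasi-geostrophic equation in the whole space}, Discrete Contin. Dyn. Syst. 21 (2008).

\bibitem{FS} S. Friedlander and R. Shvydkoy, {\it The unstable spectrum of the surface quasi-geostrophic equation}, J. Math. Fluid Mech. 7 (2005).

\bibitem{GK} I. Gohberg and M. Krein, {\it Introduction to the theory of linear nonselfadjoint operators}, Amer. Math. Soc., 1969.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, {\it A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.

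\bibitem{Iw} T. Iwabuchi, {\it An application of spectral localization to critical SQG on a ball}, arXiv preprint (2021).

\bibitem{IMT1} T. Iwabuchi, T. Matsuyama and K. Taniguchi, {\it Boundedness of spectral multipliers for Schr\"odinger operators on open sets}, Rev. Mat. Iberoam. 34 (2018).

\bibitem{IMT2} T. Iwabuchi, T. Matsuyama and K. Taniguchi, {\it Besov spaces on open sets}, Bull. Sci. Math. 152 (2019).

\bibitem{JS} H. Jia and V. \v Sver\'ak, {\it Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, {\it Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. 167 (2007), 445--453.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, {\it Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

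\bibitem{LS} E. Lenzmann and A. Schikorra, {\it Sharp commutator estimates via harmonic extensions}, Nonlinear Anal. 193 (2020).

\bibitem{LZ} Z. Lin and C. Zeng, {\it Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).

\bibitem{Ma} F. Marchand, {\it Weak-strong uniqueness criteria for the critical quasi-geostrophic equation}, Physica D 237 (2008), 1346--1351.

\bibitem{MS} F. Mengual and M. Solera, {\it Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations}, arXiv:2601.00331.

\bibitem{MeSi} L. D. Meshalkin and Ya. G. Sinai, {\it Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961).

\bibitem{Se} R. Seeley, {\it Interpolation in $L^p$ with boundary conditions}, Studia Math. 44 (1972).

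\bibitem{SV} L. Stokols and A. Vasseur, {\it H\"older regularity up to the boundary for critical SQG on bounded domains}, Arch. Ration. Mech. Anal. 236 (2020).

\bibitem{Vi} M. Vishik, {\it Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I, II}, arXiv:1805.09426, arXiv:1805.09440.

\bibitem{WZ} H. Wang and Z. Zhang, {\it A frequency localized maximum principle applied to the 2D quasi-geostrophic equation}, Comm. Math. Phys. 301 (2011).

\bibitem{Yu} U. K. Yuzbasioglu, {\it Uniqueness of Leray solutions to critical dissipative SQG for generic supercritical initial data}, arXiv:2612.15191.

\end{thebibliography}

\end{document}
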